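\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\numberwithin{equation}{section}

\begin{document}
\title[Sampling exponential random graphs]{Sampling from exponential random graph models with interactions of arbitrary sign and strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fitting an exponential random graph model requires samples from it, or estimates of its normalizing constant. The usual Markov chains can take exponential time. Outside the weak interaction regime, the known general guarantees need attractive interactions and noncritical parameters. We give a polynomial time sampler, and a fully polynomial randomized approximation scheme for the normalizing constant, under one assumption: the variational problem for the neighborhood of a single vertex has nondegenerate maximizers. The interactions may have any sign and strength, and the model may break symmetry. We verify the assumption for all attractive models, including the critical ones, for all repulsive models built from trees and even cycles, and for the edge-triangle model with strong repulsion, whose typical graphs are nearly bipartite.
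\end{abstract}
\maketitle

\section{Introduction}
Let $F_1,\ldots,F_m$ be finite simple graphs and let $\beta_1,\ldots,\beta_m$ be real numbers. The associated exponential random graph model gives a graph $X$ on $[n]=\{1,\ldots,n\}$ the probability
\begin{equation}\label{model}
\pi_n(X):=\frac{e^{H(X)}}{Z_n},\qquad H(X):=n^2\sum_{l=1}^m\beta_l\,t(F_l,X),
\end{equation}
where $t(F,X)$ is the homomorphism density of $F$ in $X$. These models are a standard tool for social networks \cite{fs}, and likelihood inference for them rests on simulation \cite{snijders}. It is a basic open problem whether, for a fixed model, one can sample from $\pi_n$ and approximate $Z_n$ in time polynomial in $n$.

Most of what is known concerns attractive models, in which every coefficient except that of the edge is nonnegative. Bhamidi, Bresler and Sly \cite{bbs} showed that the Glauber dynamics mixes rapidly at high temperature, and that local chains need exponential time at low temperature. Bresler, Nagaraj and Nichani \cite{bnn} showed that, outside a critical set of parameters, a suitable Erd\H{o}s--R\'enyi initialization removes this obstacle. Both papers use the fact that an attractive model resembles a mixture of Erd\H{o}s--R\'enyi graphs. This fails for repulsive interactions: a strong penalty on triangles makes the graph nearly bipartite \cite{cd}. For general signs, $\log Z_n$ is known up to $o(n^2)$ \cite{cd,cdembo}, and $\pi_n$ is close in transportation distance to a mixture of block models \cite{eg}. These approximations are much weaker than relative error and total variation. We know of no earlier polynomial time sampler in a phase with broken symmetry.

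Here we solve both problems for every model that is nondegenerate in the sense of Definition \ref{nondeg}. Our starting point is an idea of Bhattacharya and Chatterjee \cite{bc} from matrix completion. A matrix of approximately low rank is close to a block matrix, and it remains so when a Lipschitz function is applied to its entries. In our setting the function is the logistic function, and the idea shows that only finitely many types of vertices occur. Given the types, we modify $H$ on unlikely graphs so that the Glauber dynamics mixes rapidly from every initial state. By symmetry, only polynomially many assignments of types have to be examined.

The closest work in method is that of Koehler, Lee and Risteski \cite{klr}. They sample from Ising models with a bounded number of outlying eigenvalues, by searching over a grid of order parameters. We use such a grid too. But the Hessian of $H$ typically has of order $n$ outlying eigenvalues, and it changes with the graph, so a grid alone is not enough.

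We do not settle the degenerate case, and we do not prove that nondegeneracy is generic. Both questions remain open.

\section{Results}
\subsection{The problem}
A graphon is a symmetric measurable map $W:[0,1]^2\to[0,1]$. We identify each vertex of $[n]$ with an interval of length $1/n$. An $n\times n$ matrix $X$ then becomes a kernel on $[0,1]^2$, and its row $X_v$ becomes a function on $[0,1]$. We write $\|\cdot\|$ for $L^2$ norms and $\|\cdot\|_\op$ for the operator norm on $L^2[0,1]$. A vector $\xi=(\xi_e)$ indexed by the pairs of vertices is regarded as a symmetric matrix with zero diagonal, and $|\xi|^2:=\sum_e\xi_e^2$. The formula \eqref{model} defines $H$ as a polynomial on such vectors. Put
\[
h(u):=-u\log u-(1-u)\log(1-u),\qquad \sigma(u):=\frac{e^u}{1+e^u}.
\]
Let $\mathcal M$ be the set of graphons that maximize
\begin{equation}\label{var}
\sum_l\beta_l\,t(F_l,W)+\frac12\iint h(W).
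\end{equation}
By \cite[Theorem 3.2]{cd}, $\mathcal M$ is nonempty and compact in the cut distance $\delta_\Box$, and for each $\delta>0$ there are $C,C'>0$ such that
\begin{equation}\label{ldp}
\pi_n(\delta_\Box(X,\mathcal M)>\delta)\le Ce^{-C'n^2}.
\end{equation}

A {\it column} is a measurable map $f:[0,1]\to[0,1]$. It describes the neighborhood of one additional vertex. Define
\begin{align*}
\Psi_W(f)&:=\sum_l\beta_l\sum_{i\in V(F_l)}\int\prod_{j\sim i}f(x_j)\prod_{jj'\in E(F_l-i)}W(x_j,x_{j'})\prod_{j\ne i}dx_j,\\
\Phi_W(f)&:=\int h(f)+\Psi_W(f).
\end{align*}
For edges and triangles, $\Phi_W$ is, up to a factor, the `worth' of Radin and Sadun \cite{rs}. A column is {\it optimal} if it maximizes $\Phi_W$.

\begin{defn}\label{nondeg}
The model is {\it nondegenerate} if for every $W\in\mathcal M$, every optimal column $f$, and every nonzero $\zeta\in L^2[0,1]$,
\[
\nabla^2\Psi_W(f)[\zeta,\zeta]<\int\frac{\zeta^2}{f(1-f)}.
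\]
\end{defn}

The model is fixed throughout, and the input is $n$ and an accuracy $\ve\in(0,1)$. Algorithms may store finitely many real constants that depend on the model. Arithmetic and exponentiation have unit cost.

\subsection{Penalized models}\label{pensec}
Assume that the model is nondegenerate and take $W\in\mathcal M$. Lemma \ref{blocks} will show that there are finitely many optimal columns $f_1,\ldots,f_k$. The sets $I_a:=\{x:W(x,\cdot)=f_a\}$ partition $[0,1]$ up to a null set, and each $f_a$ is constant on them. Let $\mu_a$ be the measure of $I_a$, and let $K:=\{a:\mu_a>0\}$. For $b\in K$, let $p_{ab}=p_{ba}\in(0,1)$ be the value of $f_a$ on $I_b$. If $a,b\notin K$, let $p_{ab}:=1/2$. Put $z^a:=(\mu_bp_{ab})_{b\in K}$.

A {\it labeling} is a map $c:[n]\to[k]$. It has classes $V_a:=c^{-1}(a)$ of sizes $n_a$, and a block matrix $P^c$ with entries $p_{uv}:=p_{c(u)c(v)}$. For a function $f$ on $[0,1]$, let $z(f):=(\int_{V_b}f)_{b\in K}$. We measure the deviation of $X$ from $P^c$ by
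\begin{gather*}
d_v:=z(X_v)-z^{c(v)},\qquad B:=\Bigl(\frac1n\sum_{v\in V_a}d_{vb}\Bigr)_{a,b\in K},\\
Q:=t(C_4,X-P^c)+\frac1n\sum_v|d_v|^2,
\end{gather*}
where $C_4$ is the $4$-cycle. The first term of $Q$ is the sum of the fourth powers of the eigenvalues of the kernel $X-P^c$. So it is convex in $X$, and $\|X-P^c\|_\op\le Q^{1/4}$. Also $|B|\le\sqrt Q$.

Let $\ell(X):=\sum_e\sigma^{-1}(p_e)X_e$. For $y\in\rr^{K\times K}$, the penalized Hamiltonian is
\begin{equation}\label{pen}
H_{c,y}:=\ell+\chi(Q)(H-\ell)-n\sum_vg_1(|d_v|^2)-n^2g_2(Q)-\Lambda n^2|B-y|^2.
\end{equation}
The functions $\chi,g_1,g_2$ and three positive constants $\Lambda,\eta_1,\eta$ are chosen in Section \ref{gapsec}. They depend on $W$ but not on $n$. We have $g_1=0$ on $[0,\eta_1]$, and $g_2=0$ and $\chi=1$ on $[0,\eta]$.

Call $c$ {\it admissible} if $|n_a/n-\mu_a|\le\eta$ for all $a$. Call $y$ admissible if its entries are multiples of $1/n$ and $|y|\le2\sqrt\eta$. An admissible labeling is {\it $q$-faithful} to $X$ if $Q\le\eta$, and $|d_v|^2\le\eta_1$ for all but at most $q$ vertices.

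\subsection{The algorithm}
The algorithm uses a finite set $\mathcal W\subseteq\mathcal M$ and constants $\theta,C_*>0$, chosen in Section \ref{mainsec}. Fix an easily computed order on the pairs $(W,c)$ with $W\in\mathcal W$.
\begin{enumerate}
\item Let $q\ge0$ be the least integer with $e^{-\theta(q+1)n}\le\ve/4$. If $q>\theta n$, or if $n$ is below a fixed threshold, solve the problem by listing all graphs.
\item For each $W\in\mathcal W$ and all admissible $c$ and $y$, estimate $\sum_Xe^{H_{c,y}(X)}$. This sum depends on $c$ only through $n_1,\ldots,n_k$.
\item Draw $(W,c,y)$ with probability proportional to these estimates. Then draw $X$ by running the Glauber dynamics of $H_{c,y}$.
\item Reject unless $(W,c)$ is the first pair that is $q$-faithful to $X$, and $y$ is obtained by rounding the entries of $B$ down to multiples of $1/n$. If both conditions hold, accept with probability
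\[
\exp\bigl(H(X)-H_{c,y}(X)-C_*(qn+1)\bigr).
\]
\item Repeat steps (3) and (4) until a graph is accepted.
\end{enumerate}

\subsection{Running time results}
The first theorem says that the penalized models are easy to simulate. Here the Glauber dynamics resamples each edge at rate one from its conditional law.

\begin{thm}\label{gapthm}
Suppose that the model is nondegenerate and $W\in\mathcal M$. The data in \eqref{pen} can be chosen so that the following holds for some $\gamma>0$ and all large $n$. For all admissible $c,y$ and all $s\in[0,1]$, the Glauber dynamics of $G_s:=(1-s)\ell+sH_{c,y}$ has spectral gap at least $\gamma/2$.
\end{thm}

The second theorem is our main result.

\begin{thm}\label{mainthm}
For every nondegenerate model there are randomized algorithms, with running time polynomial in $n$ and $1/\ve$, that output
\begin{enumerate}
\item a graph whose law is within $\ve$ of $\pi_n$ in total variation;
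\item a number that lies in $[(1-\ve)Z_n,(1+\ve)Z_n]$ with probability at least $3/4$.
\end{enumerate}
\end{thm}

\begin{remark}
Nondegeneracy is a condition on one vertex. It allows \eqref{var} to have many maximizers, and it allows the second variation of \eqref{var} to be singular. This is why coexistence curves and critical points can be covered.
\end{remark}
\begin{remark}
The degree of the polynomial depends on the model, and we make no claim of practical speed. Where \cite{bnn} applies, its bound of $O(n^2\log n)$ steps is much better than ours.
\end{remark}

\subsection{Proof sketch}
Any two edges interact with strength $O(1/n)$. For such systems, a spectral gap follows if the Hessian of the Hamiltonian is everywhere smaller than the diagonal matrix of inverse conditional variances. When $X$ is close to a block matrix, the Hessian of $H$ is close to a quadratic form in a bounded number of statistics per vertex, together with a bounded number of global statistics. Nondegeneracy controls the former, and the last term of \eqref{pen} controls the latter. The other penalties are convex. They take over when one row, or the whole graph, moves away from the block matrix.

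For Theorem \ref{mainthm}, we show that almost every graph drawn from $\pi_n$ has a faithful labeling. We also show that the penalized models together have total weight at most a polynomial multiple of $Z_n$. So the rejection step costs only a polynomial factor.

\subsection{Examples}
In the next theorem, $F_1$ is a single edge and the other graphs have at least two edges.

\begin{thm}\label{exthm}
The model is nondegenerate in each of the following cases.
\begin{enumerate}
\item $\beta_2,\ldots,\beta_m\ge0$.
\item $\beta_2,\ldots,\beta_m\le0$ and every element of $\mathcal M$ is constant. The latter condition is automatic if $F_2,\ldots,F_m$ are trees or even cycles.
\item $m=2$, $F_2$ is a triangle, and $\beta_2$ is below a threshold depending on $\beta_1$.
\end{enumerate}
\end{thm}

Thus Theorem \ref{mainthm} covers attractive models with no exceptions. In case (3) the elements of $\mathcal M$ are not constant.

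\section{Proof of Theorem \ref{gapthm}}\label{gapsec}
From now on, $C$ denotes a constant that depends only on the model and on $W$, unless stated otherwise. The first lemma does not need nondegeneracy. For edges and triangles, its statement about rows appears in \cite{rs}.

\begin{lmm}\label{el}
If $W\in\mathcal M$, then almost every row of $W$ is an optimal column, and every optimal column satisfies $f=\sigma(\nabla\Psi_W(f))$.
\end{lmm}
\begin{proof}
Take a column $f$ and a set $A$ of measure $\alpha$. For $x\in A$ and $y\notin A$, replace $W(x,y)$ and $W(y,x)$ by $f(y)$. This changes \eqref{var} by
\[
\int_A\bigl(\Phi_W(f)-\Phi_W(W(x,\cdot))\bigr)dx+O(\alpha^2).
\]
If the rows that are not optimal had positive measure, we could make this positive.

Next, let $f$ be optimal and move it slightly towards another column $f'$. By the concavity of $h$, we see that $f$ maximizes $\int h(f')+\langle\nabla\Psi_W(f),f'\rangle$ over all $f'$. Pointwise maximization gives the equation.
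\end{proof}

The next lemma uses the argument of \cite{bc}. Finite block structure has been proved for certain constrained models by other methods \cite{krrs,rs}.

\begin{lmm}\label{blocks}
In a nondegenerate model, each $W\in\mathcal M$ has finitely many optimal columns, and they have the structure described in Subsection \ref{pensec}.
\end{lmm}
\begin{proof}
The function $\nabla\Psi_W(f)$ is a finite sum of terms
\[
y\mapsto\int w(x_1,\ldots,x_d)\,W(y,x_1)\cdots W(y,x_d)\,dx_1\cdots dx_d,
\]
where only $w$ depends on $f$, and $|w|\le C$. Each of these operators is Hilbert--Schmidt. Truncate its singular value decomposition, and round the remaining singular functions to step functions. For each $\alpha>0$, this gives one finite partition of $[0,1]$ such that every $\nabla\Psi_W(f)$ is within $\alpha$ in $L^2$ of a function constant on its parts. Since $\sigma$ is $1$-Lipschitz, Lemma \ref{el} shows that the optimal columns have the same property. They also form a closed and bounded set, which is therefore compact in $L^2$.

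Suppose that optimal columns $f^i\ne f$ converge to $f$, and put $\zeta_i:=(f^i-f)/\|f^i-f\|$. Subtracting the equations for $f^i$ and $f$ gives $\zeta_i=s_iM_i\zeta_i$. Here the $s_i$ are uniformly bounded functions converging in measure to $f(1-f)$, and the $M_i$ are uniformly bounded kernels converging in $L^2$ to $M:=\nabla^2\Psi_W(f)$. Along a subsequence, $\zeta_i$ has a weak limit $\zeta$. Since $M$ is compact, the equation shows that the convergence is strong. Hence $\|\zeta\|=1$ and $\zeta=f(1-f)M\zeta$, contrary to nondegeneracy. So the compact set is finite.

On $I_a\times I_b$ we have $W(x,y)=f_a(y)=f_b(x)$, so $W$ is constant there. It follows that $\Psi_W(f)=\psi((\int_{I_b}f)_{b\in K})$ for a polynomial $\psi$. By Lemma \ref{el}, each $f_a$ is constant on each $I_b$.
\end{proof}

We record some consequences. The points $z^a$ are distinct, and $\partial_b\psi(z^a)=\sigma^{-1}(p_{ab})$. By Jensen's inequality, these points are exactly the maximizers of
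\begin{equation}\label{phi}
\phi(z):=\psi(z)+\sum_{b\in K}\mu_bh(z_b/\mu_b),\qquad 0\le z_b\le\mu_b.
\end{equation}
Write $\lambda_{ab}:=1/(p_{ab}(1-p_{ab}))$. Nondegeneracy, applied to step functions $\zeta$, gives $\gamma\in(0,1/4)$ such that
\begin{equation}\label{nd}
\nabla^2\psi(z^a)[r,r]\le(1-4\gamma)\sum_{b\in K}\frac{\lambda_{ab}r_b^2}{\mu_b}\qquad(a\in[k],\ r\in\rr^K).
\end{equation}

For $\alpha\in(0,1]$, call a labeling $c$ an {\it $\alpha$-fit} for $X$ if $\|X-P^c\|_\op\le\alpha$ and $|n_a/n-\mu_a|\le\alpha$ for all $a$. Given a direction $\xi$, denote the derivatives of $d_v$ and $B$ in this direction by
\[
r_v:=z(\xi_v),\qquad \rho:=\Bigl(\int_{V_a\times V_b}\xi\Bigr)_{a,b\in K}.
\]
Note that $n\sum_v\|\xi_v\|^2=n^2\|\xi\|^2=2|\xi|^2$.

\begin{lmm}\label{fit}
There is a constant $C_0$ such that if $c$ is an $\alpha$-fit for a graph $X$, then for all columns $f$, vertices $v$ and directions $\xi$,
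\begin{gather}
|\Psi_X(f)-\psi(z(f))|\le C\sqrt\alpha,\label{fit0}\\
\frac1n\sum_{u\ne v}\bigl(\partial_{uv}H(X)-\sigma^{-1}(p_{uv})\bigr)^2\le C(|d_v|^2+\alpha),\label{fit1}\\
\nabla^2H(X)[\xi,\xi]\le n\sum_v\nabla^2\psi(z(X_v))[r_v,r_v]+C_0n^2|\rho|^2+C\sqrt\alpha\,|\xi|^2.\label{fit2}
\end{gather}
\end{lmm}
\begin{proof}
Consider the derivative of order $i\in\{0,1,2\}$ of $\Psi_X$ at $f$, in a direction $\zeta$. Replace its factors $X(x_j,x_{j'})$ by $P^c(x_j,x_{j'})$, one at a time. The graphs $F_l$ are simple, so no other factor involves both $x_j$ and $x_{j'}$. Integrating over these two variables first, we see that each replacement costs at most $C\|X-P^c\|_\op\|\zeta\|^i$.

After the replacements, the expression depends only on the class sizes and on the integrals of $f$ and $\zeta$ over the classes. A class with label outside $K$ has measure at most $\alpha$, so the integral of $\zeta$ over it is at most $\sqrt\alpha\|\zeta\|$ in absolute value. Thus the derivative is within $C\sqrt\alpha\|\zeta\|^i$ of the derivative of $\psi$ at $z(f)$ in the direction $z(\zeta)$.

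The case $i=0$ is \eqref{fit0}. The case $i=1$ gives \eqref{fit1}, because $\partial_{uv}H(X)$ is the value of $\nabla\Psi_X(X_v)$ at $u$, and $z(X_v)=z^{c(v)}+d_v$.

The Hessian of $H$ is a sum over ordered pairs of distinct edges of the graphs $F_l$, with $\xi$ placed on those two edges. The pairs that share a vertex contribute
\[
n\sum_v\nabla^2\Psi_X(X_v)[\xi_v,\xi_v],
\]
to which we apply the case $i=2$. For a disjoint pair, replace $X$ by $P^c$ on the other edges. As above, this costs at most $C\alpha n^2\|\xi\|^2$. What remains is $n^2$ times a bounded quadratic form in the integrals of $\xi$ over the sets $V_a\times V_b$. If $a$ or $b$ is outside $K$, such an integral is at most $\sqrt\alpha\|\xi\|$ in absolute value. This proves \eqref{fit2}.
\end{proof}

Increase $C_0$ so that it also bounds the norm of $\nabla^2\psi$ on $[0,1]^K$. Each edge belongs to two rows. The next lemma shows that it is counted only once, apart from a global term. Put
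\[
S_v(\xi):=\sum_{b\in K}\lambda_{c(v)b}\frac{n^2r_{vb}^2}{n_b},\qquad\lambda_e:=\frac1{p_e(1-p_e)}.
\]

\begin{lmm}\label{proj}
There is a constant $C_1$ such that if $n_b\ge\mu_bn/2$ for all $b\in K$, then
\[
\sum_vS_v(\xi)\le\sum_e\lambda_e\xi_e^2+C_1n^2|\rho|^2.
\]
\end{lmm}
\begin{proof}
Let $\xi^{ab}$ be the submatrix of $\xi$ on $V_a\times V_b$, and let $\Pi_b$ be the projection onto the constant vectors on $V_b$. In terms of Frobenius norms, the left side is $\sum_{a\in[k],b\in K}\lambda_{ab}\|\xi^{ab}\Pi_b\|_F^2$. Left and right multiplication are commuting projections, so
\[
\|\xi^{ab}\Pi_b\|_F^2+\|\Pi_a\xi^{ab}\|_F^2\le\|\xi^{ab}\|_F^2+\|\Pi_a\xi^{ab}\Pi_b\|_F^2.
\]
For $a,b\in K$, the last term equals $n^4\rho_{ab}^2/(n_an_b)$. Multiply by $\lambda_{ab}/2$ and sum over $a,b\in K$. For $a\notin K$, use $\|\xi^{ab}\Pi_b\|_F\le\|\xi^{ab}\|_F$.
\end{proof}

Our criterion for a spectral gap follows the discrete Bochner method of \cite{bcdp}. Let $\omega_{ee'}:=1/n$ if the pairs $e$ and $e'$ intersect, and $\omega_{ee'}:=1/n^2$ otherwise.

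\begin{lmm}\label{bochner}
Fix $L,\gamma>0$. Let $G$ be a $C^3$ function on $[0,1]^{\binom n2}$ such that
\begin{equation}\label{smooth}
|\partial_eG|\le L,\quad|\partial_e^2G|\le\frac Ln,\quad|\partial_e\partial_{e'}G|\le L\omega_{ee'},\quad|\partial_e^2\partial_{e'}G|\le\frac{L\omega_{ee'}}n
\end{equation}
for all $e\ne e'$. Suppose that for every graph $X$ and every $\xi$,
\begin{equation}\label{convex}
\nabla^2G(X)[\xi,\xi]\le(1-\gamma)\sum_e\frac{\xi_e^2}{\sigma'(\partial_eG(X))}.
\end{equation}
If $n$ is large in terms of $L$ and $\gamma$, then the Glauber dynamics of the measure proportional to $e^G$ has spectral gap at least $\gamma/2$.
\end{lmm}
\begin{proof}
In this proof, constants depend only on $L$. For a function $u$ on graphs, let $D_eu$ be its value with $X_e=1$ minus its value with $X_e=0$. Let $m_e:=\sigma(D_eG)$ and $s_e:=m_e(1-m_e)$ be the conditional mean and variance of $X_e$. The generator and the Dirichlet form are
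\[
\mathcal Lu=-\sum_e(X_e-m_e)D_eu,\qquad\mathcal D(u)=\sum_e\ee[s_e(D_eu)^2].
\]
Take two distinct edges, call them $1$ and $2$, and condition on all the others. Write $\ee'$ for the conditional expectation and $J:=D_1D_2G=O(\omega_{12})$. On this square, $u$ is a constant plus $aX_1+bX_2+wX_1X_2$. Consider
\[
R:=\ee'\bigl[\bigl((X_1-m_1)(X_2-m_2)+Js_1s_2\bigr)D_1u\,D_2u\bigr].
\]
This is a linear combination of $ab$, $aw$, $bw$ and $w^2$, with coefficients that are smooth in $J$ and in the two bounded conditional fields. At $J=0$ it equals $s_1s_2w^2$. So the coefficients of $aw$ and $bw$ are $O(J)$, and that of $w^2$ is bounded below by a positive constant. The coefficient of $ab$ is $O(J^2)$, because
\[
\ee'[(X_1-m_1)(X_2-m_2)]=-\ee'[s_1D_1m_2]=-J\,\ee'[s_1s_2]+O(J^2).
\]
Minimizing over $w$, we get
\[
R\ge-CJ^2(a^2+b^2)\ge-C\omega_{12}^2\,\ee'[s_1(D_1u)^2+s_2(D_2u)^2].
\]
Now expand $\ee(\mathcal Lu)^2$ and put $\xi_e:=s_eD_eu$. The diagonal terms sum to $\mathcal D(u)$. Since $\sum_{e'}\omega_{ee'}^2=O(1/n)$, we obtain
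\[
\ee(\mathcal Lu)^2\ge(1-O(1/n))\mathcal D(u)-\ee\sum_{e\ne e'}(D_eD_{e'}G)\,\xi_e\xi_{e'}.
\]
By \eqref{smooth}, the matrix in the last sum differs from $\nabla^2G(X)$ by a symmetric matrix with absolute row sums $O(1/n)$. Also $s_e=(1+O(1/n))\sigma'(\partial_eG(X))$. Hence \eqref{convex} gives $\ee(\mathcal Lu)^2\ge(\gamma-O(1/n))\mathcal D(u)$. Apply this to the nonconstant eigenfunctions of $\mathcal L$.
\end{proof}

We now choose the data in \eqref{pen}. Let $\Lambda:=C_0+C_1+1$. Let $\eta_1$ be small, and let $\eta$ be small in terms of $\eta_1$. Take $C_2\ge1$ such that $|H-\ell|\le C_2n^2$ and $|\nabla(H-\ell)|\le C_2n$ on the unit cube. Choose piecewise polynomial $C^3$ functions as follows.
\begin{itemize}
\item $\chi$ takes values in $[0,1]$, equals $1$ on $[0,3\eta]$, and vanishes on $[4\eta,\infty)$.
\item $g_1$ is convex, vanishes on $[0,\eta_1]$, and has slope $\Lambda$ on $[2\eta_1,\infty)$.
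\item $g_2$ is convex, vanishes on $[0,\eta]$, and satisfies $g_2'(2\eta)=\Lambda$ and $g_2(3\eta)\ge2C_2$. Moreover, on $[2\eta,\infty)$,
\begin{equation}\label{g2}
g_2'\ge\Lambda+C_2|\chi'|,\qquad g_2''\ge C_2^2(\chi')^2+C_2|\chi''|.
\end{equation}
\end{itemize}
The last requirements are met by letting $g_2''$ become very large after $2\eta$.

\begin{lmm}\label{hess}
If $\eta_1$ and then $\eta$ are small enough, then $G_s$ satisfies \eqref{convex} for all admissible $c,y$ and all $s\in[0,1]$.
\end{lmm}
\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to zero with $\eta$ when $\eta_1$ is fixed, uniformly in everything else. If $Q\le4\eta$, then $c$ is a $(4\eta)^{1/4}$-fit and Lemma \ref{fit} applies. We have $\nabla^2G_s=s\nabla^2H_{c,y}$. All three penalties in \eqref{pen} are convex, and
\begin{equation}\label{qhess}
n^2\nabla^2Q[\xi,\xi]\ge2n\sum_v|r_v|^2.
\end{equation}

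If $Q\ge4\eta$, then $\nabla^2H_{c,y}$ is negative semidefinite, and there is nothing to prove.

Next suppose that $2\eta\le Q\le4\eta$. Write $Q'$ and $Q''$ for the derivatives of $Q$ in the direction $\xi$. The second derivative of $\chi(Q)(H-\ell)$ in this direction is at most
\[
\chi\,\nabla^2H[\xi,\xi]+C_2n^2\bigl(|\chi'|Q''+|\chi''|(Q')^2\bigr)+2C_2n|\chi'Q'||\xi|.
\]
The last term is at most $|\xi|^2+C_2^2n^2(\chi'Q')^2$. So \eqref{g2} gives
\[
\nabla^2H_{c,y}[\xi,\xi]\le\chi\,\nabla^2H[\xi,\xi]+|\xi|^2-\Lambda n^2Q''-2\Lambda n^2|\rho|^2.
\]
By \eqref{fit2} and \eqref{qhess}, this is at most $2|\xi|^2$. Since $\sigma'\le1/4$, \eqref{convex} follows.

Finally, suppose that $Q\le2\eta$. Call $v$ {\it near} if $|d_v|^2\le2\eta_1$. At most $n\eta/\eta_1$ vertices are not near. For such a vertex, the row penalty contributes at most $-2\Lambda n|r_v|^2$ to the Hessian, which cancels its term in \eqref{fit2}. For near vertices we use \eqref{nd} and the continuity of $\nabla^2\psi$. The result is
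\begin{equation}\label{inner}
\nabla^2H_{c,y}[\xi,\xi]\le(1-3\gamma)\sum_{v\text{ near}}S_v(\xi)-C_1n^2|\rho|^2+o(1)|\xi|^2.
\end{equation}

Call an edge $e$ {\it regular} if $|\partial_eH_{c,y}(X)-\sigma^{-1}(p_e)|\le\gamma$. Let $E^3$ be the kernel of the operator $(X-P^c)^3$. In the present range, $g_1'$ and $g_2'$ are at most $\Lambda$. So the derivative of the penalties with respect to $X_{uv}$ is at most
\[
C\Lambda\bigl(|d_v|+|d_u|+|E^3(v,u)|+|B-y|\bigr)
\]
in absolute value. For fixed $v$, the last three terms have mean square $o(1)$ over $u$. For the term $E^3$, this holds because $\|E^3(v,\cdot)\|\le\|X-P^c\|_\op^2$. Together with \eqref{fit1} and Markov's inequality, this shows that each near vertex meets at most $\kappa^2n$ irregular edges, where
\[
\kappa^2=C\Lambda^2\gamma^{-2}\eta_1+o(1).
\]
After enlarging the $o(1)$ term, there are also at most $\kappa^2n^2$ irregular edges in all. We may assume that $\kappa\le1$.

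Let $\xi'$ agree with $\xi$ on the regular edges and vanish elsewhere. By the Cauchy--Schwarz inequality, passing from $\xi$ to $\xi'$ changes $r_v$ by at most $\kappa\|\xi_v\|$ for near $v$, and changes $\rho$ by at most $2\kappa\|\xi\|$. Apply Lemma \ref{proj} to $\xi'$ and substitute in \eqref{inner}. We get
\[
\nabla^2H_{c,y}[\xi,\xi]\le(1-3\gamma)\sum_{e\text{ regular}}\lambda_e\xi_e^2+(C\kappa+o(1))|\xi|^2.
\]
The right side is nonnegative, so it also bounds $\nabla^2G_s[\xi,\xi]$. For a regular edge, $\partial_eG_s(X)$ is within $\gamma$ of $\sigma^{-1}(p_e)$. Since $\log\sigma'$ is $1$-Lipschitz, $\lambda_e\le e^\gamma/\sigma'(\partial_eG_s(X))$. As $(1-3\gamma)e^\gamma\le1-2\gamma$, we obtain \eqref{convex} once $C\kappa+o(1)\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gapthm}]
By Lemmas \ref{bochner} and \ref{hess}, it suffices to check \eqref{smooth} with $L$ independent of $n,c,y$ and $s$.

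Each derivative of $n^2t(F,X)$ selects a new edge of $F$ and fixes the images of its endpoints. If $j$ vertices of $F$ are fixed, the result is $O(n^{2-j})$. The derivatives $\partial_e$ and $\partial_e^2$ fix at least $2$ and $3$ vertices. The derivatives $\partial_e\partial_{e'}$ and $\partial_e^2\partial_{e'}$ fix at least $3$ and $4$ vertices if $e$ meets $e'$, and at least $4$ and $5$ otherwise. So $H$ and $n^2t(C_4,X-P^c)$ satisfy \eqref{smooth}.

The bounds are immediate for $\ell$, for the entries of $n^2B$, and for $n\sum_vg(d_v)$ with $g$ a fixed $C^3$ function. Lastly, suppose that $U_1,\ldots,U_j$ are $O(n^2)$ and satisfy \eqref{smooth}. By the chain rule, so does $n^2g(U_1/n^2,\ldots,U_j/n^2)$. This covers every term of \eqref{pen}.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{mainsec}
We continue with a fixed $W\in\mathcal M$. Let $\Delta$ be the least distance between two of the points $z^a$, with $\Delta:=1$ if $k=1$. We may assume that $\eta_1\le\Delta^2/27$. We will often use the fact that changing $\alpha n$ labels changes $P^c$ by $O(\sqrt\alpha)$ in operator norm, and changes $z(f)$ by $O(\alpha)$ for every column $f$.

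The first step is to recover a labeling from a bounded number of vertices. Let $X^2$ be the kernel of the square of the operator $X$. Given vertices $(v_b)_{b\in K}$, give each vertex $u$ the first label $b$ that minimizes $\|X^2(u,\cdot)-X^2(v_b,\cdot)\|$. Call the result a {\it seed labeling} of $X$. There are at most $n^k$ of them. This way of comparing vertices comes from \cite{ls}.

\begin{lmm}\label{seed}
If $\alpha$ is small enough and $c$ is an $\alpha$-fit for $X$, then some seed labeling of $X$ agrees with $c$ on all but $C\alpha n$ vertices.
\end{lmm}
\begin{proof}
We have $\|X^2-(P^c)^2\|\le\|X-P^c\|_\op(\|X\|+\|P^c\|)\le2\alpha$. So, apart from $4\alpha n$ exceptional vertices, the corresponding rows of these two kernels are within $\sqrt\alpha$ of each other.

For distinct $a,b\in K$, the nonzero function $f_a-f_b$ lies in the range of the self-adjoint operator $W$. Hence $Wf_a\ne Wf_b$. For small $\alpha$, the rows of $(P^c)^2$ with labels $a$ and $b$ are therefore a fixed positive distance apart. Choose each $v_b$ to be an unexceptional vertex of $V_b$. The seed labeling is then correct at every unexceptional vertex whose label is in $K$.
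\end{proof}

\begin{lmm}\label{cover}
There are $\delta,\theta>0$ such that for all large $n$ and all integers $0\le q\le\theta n$,
\[
\pi_n\bigl(\delta_\Box(X,W)\le\delta\text{ and no labeling is $q$-faithful to }X\bigr)\le e^{-\theta(q+1)n}.
\]
\end{lmm}
\begin{proof}
Let $\tau:=\sqrt{\eta_1}/3$. Choose $\theta_0>0$ such that $\phi\le\max\phi-4\theta_0$ at all points of the domain in \eqref{phi} whose distance from every $z^a$ is at least $\tau/2$.

Fix a set $J$ of $q+1$ vertices, and let $Y$ be obtained from $X$ by deleting the edges that meet $J$. Sort the maps $V(F_l)\to[n]$ by the number of vertices sent into $J$. This gives
\[
H(X)=(\text{a function of }Y)+n\sum_{v\in J}\Psi_Y(X_v)+O(|J|^2).
\]
Condition on $Y$, and take a seed labeling of $Y$ that is an $\alpha_0$-fit for $Y$. Compute $z$ with this labeling. By \eqref{fit0}, we may replace $\Psi_Y(X_v)$ by $\psi(z(X_v))$. We may also ignore the at most $|J|^2$ edges inside $J$. These changes multiply probabilities by at most $\exp(C(\sqrt{\alpha_0}+|J|/n)|J|n)$, and move each $z(X_v)$ by at most $|J|/n$.

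After these changes, the rows in $J$ are independent. For one row, $z$ takes at most $(n+1)^k$ values. By Stirling's formula, the logarithm of the total weight of a value $z$ is $n\phi(z')$, up to an error that is an arbitrarily small multiple of $n$ when $\alpha_0$, $\theta$ and $1/n$ are small. Here $z'$ is the point nearest to $z$ in the domain of $\phi$. So we can fix $\alpha_0$ such that, for small $\theta$ and large $n$, the event
\[
|z(X_v)-z^a|>\tau\quad\text{for all }v\in J\text{ and all }a
\]
has conditional probability at most $e^{-2\theta_0|J|n}$. Take the union over the at most $n^{|J|+k}$ choices of $J$ and the seed labeling. For large $n$, the resulting event $\mathcal B$ has probability at most $e^{-\theta_0(q+1)n}$.

Suppose now that $X\notin\mathcal B$ and $\delta_\Box(X,W)\le\delta$. Below, $o(1)$ tends to zero with $\delta$, $\theta$ and $1/n$. We use two facts about kernels with values in $[-1,1]$. If two symmetric $n\times n$ matrices are at cut distance $\delta'$, then some permutation of the vertices makes the cut norm of their difference at most $32(\delta')^{1/67}$ \cite[Theorem 2.3]{bclsv}. Also, $\|E\|_\op^4\le t(C_4,E)\le4\|E\|_\Box$ \cite[Lemma 8.12]{lovasz}. Comparing $X$ with an $n\times n$ block matrix that approximates $W$, we obtain an $o(1)$-fit $c_0$ for $X$.

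Compute $z$ with $c_0$. We claim that at most $q$ vertices have $z(X_v)$ at distance more than $2\tau$ from every $z^a$. Otherwise, let $J$ consist of $q+1$ such vertices. Then $c_0$ is an $o(1)$-fit for the corresponding $Y$. By Lemma \ref{seed}, some seed labeling of $Y$ differs from $c_0$ at $o(1)n$ vertices. This labeling is an $\alpha_0$-fit for $Y$, and it shows that $X\in\mathcal B$, a contradiction.

Let $c(v)$ be a label $a$ that minimizes $|z(X_v)-z^a|$. Every $o(1)$-fit has $Q=o(1)$. Applying this to $c_0$, we see that $c$ and $c_0$ differ at $o(1)n$ vertices. So $c$ is also an $o(1)$-fit. In particular it is admissible and has $Q\le\eta$. By the claim, it has $|d_v|\le2\tau+o(1)\le\sqrt{\eta_1}$ for all but $q$ vertices. Thus $c$ is $q$-faithful. Taking $\theta\le\theta_0$ finishes the proof.
\end{proof}

\begin{lmm}\label{total}
If $\eta$ is small enough and $n$ is large, then for every graph $X$,
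\[
\sum_{c,\,y\ \mathrm{admissible}}e^{H_{c,y}(X)}\le Cn^ke^{H(X)}.
\]
Moreover, the $0$-faithful labelings of $X$ can be listed in polynomial time.
\end{lmm}
\begin{proof}
The sum of $e^{-\Lambda n^2|B-y|^2}$ over $y$ is at most $C$. If $Q>3\eta$, then $g_2(Q)\ge2C_2$. So all such labelings together contribute at most $Ck^ne^{H(X)-C_2n^2}$.

Now let $c$ be admissible with $Q\le3\eta$. By Lemma \ref{seed}, some seed labeling $c'$ of $X$ differs from $c$ at no more than $C\eta^{1/4}n$ vertices. Let $c''(v)$ be the first label $a$ for which $z^a$ is nearest to $z(X_v)$, with $z$ computed from $c'$. There are at most $n^k$ possibilities for $c''$, and they can be computed from $X$.

If $c(v)\ne c''(v)$, then $|d_v|\ge\Delta/2-C\eta^{1/4}\ge\Delta/3$, where $d_v$ refers to $c$. Hence $|d_v|^2\ge3\eta_1$ and $g_1(|d_v|^2)\ge\Lambda\eta_1$. It follows that a $0$-faithful labeling must be one of the labelings $c''$. Since $\chi(Q)=1$, it also follows that the labelings with $Q\le3\eta$ contribute at most
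\[
Cn^k(1+ke^{-\Lambda\eta_1n})^ne^{H(X)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For each $W\in\mathcal M$, take $\delta(W)$ from Lemma \ref{cover}. By compactness, finitely many of the open balls with center $W$ and radius $\delta(W)/2$ cover $\mathcal M$. Let $\mathcal W$ be the set of their centers. Constants may now depend on $\mathcal W$ and on all the data attached to its elements. Let $\mathcal G$ be the set of graphs to which some pair $(W,c)$, with $W\in\mathcal W$, is $q$-faithful. By \eqref{ldp} and Lemma \ref{cover}, there is $\theta>0$ such that
\[
\pi_n(\mathcal G)\ge1-e^{-\theta(q+1)n}
\]
for all large $n$ and all $0\le q\le\theta n$.

Let $q$ be as in step (1). By its minimality, $e^{\theta qn}\le4/\ve$. If $q>\theta n$, the number of graphs on $[n]$ is therefore polynomial in $1/\ve$, and we are done. Otherwise $\pi_n(\mathcal G)\ge1-\ve/4$. The $q$-faithful pairs of a graph can be listed in polynomial time. For $q=0$ this is Lemma \ref{total}. For $q\ge1$, the total number of labelings is $e^{O(n)}$, which is polynomial in $1/\ve$.

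If the two conditions in step (4) hold, then
\[
H(X)-H_{c,y}(X)=n\sum_vg_1(|d_v|^2)+\Lambda n^2|B-y|^2\le C_*(qn+1)
\]
for a suitable constant $C_*$. So the acceptance rule is well defined. Let $\widetilde Z$ be the sum of $e^{H_{c,y}(X)}$ over $W\in\mathcal W$, admissible $c,y$, and all $X$.

Suppose for the moment that step (3) is exact. As in the coverage method of \cite{klm}, each $X\in\mathcal G$ can be accepted from exactly one triple $(W,c,y)$. Hence an accepted graph has law $\pi_n(\cdot\mid\mathcal G)$, and the probability of acceptance is
\begin{equation}\label{accept}
A=e^{-C_*(qn+1)}\,\pi_n(\mathcal G)\,Z_n/\widetilde Z.
\end{equation}
By Lemma \ref{total}, $\widetilde Z\le n^CZ_n$. Thus $1/A$ is bounded by a fixed polynomial $M$ in $n$ and $1/\ve$.

It remains to carry out steps (2) and (3). Every graph has probability at least $e^{-Cn^2}$ under the measure proportional to $e^{G_s}$. By Theorem \ref{gapthm}, the Glauber dynamics therefore comes within $\ve'$ of this measure in a number of steps polynomial in $n$ and $\log(1/\ve')$.

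We estimate normalizing constants by the usual annealing product; see, for example, \cite{svv}.\begin{itemize}
\item At $s=0$ the measure is a product measure, and the constant is explicit.
\item The ratio of the constants at $s+n^{-2}$ and $s$ is the mean of $\exp(n^{-2}(H_{c,y}-\ell))$ under the measure at $s$.
\item This random variable lies between two positive constants, so Hoeffding's inequality applies.
\end{itemize}
Multiplying the $n^2$ estimated ratios gives relative error $\ve'$, with failure probability $\ve''$, in time polynomial in $n$, $1/\ve'$ and $\log(1/\ve'')$.

There are polynomially many choices of $(W,n_1,\ldots,n_k,y)$. Weighting each by its multinomial coefficient, we estimate $\widetilde Z$ to relative error $\ve'$. To perform step (3), we draw one of these choices with the estimated weights, then a uniformly random labeling with the chosen class sizes, and then $X$. With $\ve''$ small enough, the resulting law is within $O(\ve')$ of the exact one in total variation.

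Take $\ve'$ to be a small multiple of $\ve/M$, and stop with an arbitrary output if $CM\log(2/\ve)$ trials are rejected. This proves part (1). For part (2), estimate $A$ by the proportion of acceptances in $CM/\ve^2$ trials, and solve \eqref{accept} for $Z_n$ with $\pi_n(\mathcal G)$ replaced by $1$.
\end{proof}

\section{Proof of Theorem \ref{exthm}}
Let $e_l$ be the number of edges of $F_l$. If $W$ is the constant $p$, then $\Psi_W(f)=\psi(\int f)$, where
\begin{equation}\label{const}
\psi(u)=\sum_l\beta_l\sum_{i\in V(F_l)}p^{e_l-\deg i}u^{\deg i}.
\end{equation}
By Jensen's inequality, the optimal columns are then constant.

\begin{proof}[Proof of part (1)]
By \cite[Theorem 4.1]{cd}, every $W\in\mathcal M$ is a constant $p\in(0,1)$ that maximizes $L(u):=\sum_l\beta_lu^{e_l}+h(u)/2$. If $\beta_2=\cdots=\beta_m=0$, the claim is trivial. Otherwise, use the inequality
\[
p^{e-d}u^d\le(1-d/e)p^e+(d/e)u^e,
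\]
which is strict if $0<d<e$ and $u\ne p$. The degrees of $F_l$ sum to $2e_l$, and for $l\ge2$ one of them lies strictly between $0$ and $e_l$. Hence
\[
\Phi_W(u)-\Phi_W(p)<2(L(u)-L(p))\le0\qquad(u\ne p).
\]
So $p$ is the only optimal column. Counting ordered pairs of edges gives $\sum_i\deg i\,(\deg i-1)\le e_l(e_l-1)$. Since $L''(p)\le0$,
\[
\psi''(p)\le\sum_l\beta_le_l(e_l-1)p^{e_l-2}\le\frac1{2p(1-p)}.
\]
As $(\int\zeta)^2\le\|\zeta\|^2$, the model is nondegenerate.
\end{proof}

\begin{proof}[Proof of part (2)]
The function \eqref{const} is concave on $[0,1]$, which gives nondegeneracy. Trees and even cycles satisfy $t(F_l,W)\ge(\iint W)^{e_l}$ \cite{sidorenko}. For these graphs, replacing a nonconstant $W$ by its mean strictly increases \eqref{var}.
\end{proof}

\begin{proof}[Proof of part (3)]
Put $b:=-6\beta_2$, $p:=\sigma(2\beta_1)$ and $h_1(u):=h(u)+2\beta_1u$. The function $h_1$ has its unique maximum $h_*>0$ at $p$, and
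\[
\Phi_W(f)=\int h_1(f)-\frac b2\langle f,Wf\rangle.
\]
Let $o(1)$ refer to $b\to\infty$, uniformly over $W\in\mathcal M$. By \cite[Theorem 7.1]{cd}, there is a set $A$ of measure $1/2$ such that $\|W-W_A\|_\Box=o(1)$. Here $W_A$ equals $p$ between $A$ and $A^c$, and vanishes elsewhere.

Comparing the values of \eqref{var} at $W$ and $W_A$, and applying Jensen's inequality on the four blocks, we get
\[
\frac{h_*}2+\frac b3\,t(F_2,W)\le\iint h_1(W)\le\frac{h_*}2+o(1).
\]
So $b\,t(F_2,W)=o(1)$. Averaging $\Phi_W$ over the rows of $W$ and using Lemma \ref{el}, we find that $\max\Phi_W=h_*/2+o(1)$.

Let $f$ be optimal. Then $\langle f,Wf\rangle=o(1)$, so $(\int_Af)(\int_{A^c}f)=o(1)$. Given the value of $\Phi_W(f)$, this forces $f$ to be within $o(1)$ in $L^1$ of $p1_A$ or of $p1_{A^c}$. Thus optimal columns are of two kinds, and two columns of the same kind have inner product at least $p^2/4$.

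By Lemma \ref{el}, $f(x)=\sigma(2\beta_1-b\langle W(x,\cdot),f\rangle)$. Hence
\[
f(x)\le\alpha:=e^{2\beta_1-bp^2/4}
\]
whenever the row at $x$ is of the same kind as $f$. This applies in particular when $f$ is itself a row of $W$. Among $f$ and the rows at $x$ and $y$, two are of the same kind, so $f(x)W(x,y)f(y)\le\alpha$ almost everywhere.

It follows that the kernel $b\sqrt{f(x)}\,W(x,y)\sqrt{f(y)}$ has Hilbert--Schmidt norm at most $b\sqrt\alpha$, which is less than $1$ for large $b$. Since $\nabla^2\Psi_W(f)=-bW$, for every nonzero $\zeta$ we get
\[
\nabla^2\Psi_W(f)[\zeta,\zeta]<\int\frac{\zeta^2}f\le\int\frac{\zeta^2}{f(1-f)}.\qedhere
\]
\end{proof}

\end{document}
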